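\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Sg}{\Sigma}
\newcommand{\sg}{\sigma}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\intt}{int}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lin}{lin}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
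\numberwithin{equation}{section}

\begin{document}

\title[Boundary regularity of isoperimetric regions]{Boundary regularity and convergence of isoperimetric regions in Euclidean convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sets of least relative perimeter for their volume in a convex body of $\rr^{n+1}$ whose boundary is not assumed to be regular. Sequences of such sets, and of their free boundaries, are known to subconverge in Hausdorff distance. We prove an $\eps$-regularity theorem valid at the boundary of any convex set, and deduce convergence up to the boundary, by means of homeomorphisms tending to the identity in $C^{0,\alpha}$, for any $\alpha<1$. This holds everywhere in $\rr^3$, and outside a set of dimension at most $n-3$ in general. For small volumes there is no exceptional set in any dimension: the isoperimetric regions are topological balls, their free boundaries are discs without interior singularities, and their rescalings subconverge in the same sense to a ball in a smallest tangent cone. An example shows that $\alpha=1$ cannot be reached.
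\end{abstract}

\maketitle

\section{Introduction}

Let $C\subset\rr^{n+1}$ be a \emph{convex body}, that is, a compact convex set with non-empty interior. An \emph{isoperimetric region} is a set $E\subset C$ with the least perimeter in $\intt C$ among the subsets of $C$ of the same volume. Its \emph{free boundary} $\Sg$ is the closure of $\ptl E\cap\intt C$. This work is concerned with the behavior of $\Sg$ near $\ptl C$ when nothing but convexity is known about $C$.

For smooth bodies this behavior is well understood. Gr\"uter and Jost \cite{GJ} extended Allard's theorem \cite{All} to the boundary, and $\Sg$ is a smooth hypersurface with boundary outside a set of dimension at most $n-7$, see Gr\"uter \cite{Gr} and Sternberg and Zumbrun \cite{SZ}. Fall \cite{Fall} proved that the regions of small volume are small smooth perturbations of half-balls.

Arbitrary convex bodies were studied by Ritor\'e and Vernadakis \cite{RV}. Their Theorems~5.11 and 5.13 assert that, when convex bodies converge in Hausdorff distance, isoperimetric regions and their free boundaries subconverge in Hausdorff distance. Their Theorem~6.6 asserts that regions of small volume, once rescaled, subconverge in the same sense to a ball centered at a vertex of a tangent cone of least solid angle. They point out that convergence up to the boundary would need a boundary regularity theorem, which was not available. These results were extended to unbounded convex sets by Leonardi, Ritor\'e and Vernadakis \cite{LRV}, and to non-collapsed spaces with lower Ricci bounds by Antonelli, Pasqualetto, Pozzetta and Semola \cite{APPS1}, \cite{APPS2}. The convergence obtained there is again in Hausdorff distance and in measure. It says nothing about the topology of $\Sg$, and does not exclude singular points close to $\ptl C$.

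Some boundary regularity is known in non-smooth domains. Edelen and Li \cite{EL} proved an Allard type theorem in domains which are locally $C^2$ images of convex polyhedral cones, and bounded the dimension of the singular set in such a domain by $n-2$, with better bounds under conditions on the dihedral angles. Their constants depend on the model cone, so the result does not pass to general convex sets by approximation. Leonardi and Vianello described the conical blow-ups in convex sets of $\rr^3$ and proved that $\Sg$ avoids the vertices \cite{LV1}, and they obtained a monotonicity formula under a visibility condition \cite{LV2}. The $\eps$-regularity theorem of Mondino and Semola \cite{MS} concerns balls in which the ambient space is almost Euclidean, and so does not apply at $\ptl C$. We know of no earlier $\eps$-regularity theorem at the boundary of a general convex set.

We prove such a result in Theorem~\ref{thm:eps}. If, in some ball, $\Sg$ is close to a hyperplane and $C$ is close to a cylinder orthogonal to it, then the same happens at all nearby points of $\Sg$ and at all smaller scales. The constants depend on $C$ only through the size of an inscribed ball. By Theorem~\ref{thm:dim} the hypothesis is satisfied at every point of $\Sg$ when $n\le2$, and outside a set of dimension at most $n-3$ otherwise. Proposition~\ref{prop:cone} shows that this bound is attained by local minimizers: an axial hyperplane in a wide circular cone of $\rr^4$ minimizes perimeter. This was asked in \cite{LV1}, and was known in $\rr^{m}$ for $m\ge5$ by the work of Vianello \cite{Via}.

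Our main results, Theorems~\ref{thm:conv} and \ref{thm:small}, strengthen the convergence theorems of \cite{RV}. Let $E_i\subset C_i$ be isoperimetric regions converging to $E\subset C$, and let $0<\alpha<1$. We construct homeomorphisms $\Phi_i:C\to C_i$ with
\[
\|\Phi_i-\id\|_{C^{0,\alpha}}+\|\Phi_i^{-1}-\id\|_{C^{0,\alpha}}\to0,
\]
which take $E$ to $E_i$, and free boundary to free boundary, away from the exceptional set. In $\rr^3$ they do so everywhere. For small volumes we obtain the same convergence, in every convex body of every dimension, with no exceptional set. In particular, \emph{an isoperimetric region of small volume in any convex body is a topological ball, and its free boundary is a disc which is smooth in the interior of the body}.

In view of the smooth and polyhedral cases one would expect $C^1$ convergence. We show in Theorem~\ref{thm:example} that this is false, and that the range $\alpha<1$ is optimal: there is a convex body in $\rr^3$ in which the tangent plane to the free boundary of any isoperimetric region has no limit at any point of $\Sg\cap\ptl C$. We do not decide whether the maps $\Phi_i$ can be taken uniformly bilipschitz, and we make no claim at the exceptional points.

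The proof of Theorem~\ref{thm:eps} follows De Giorgi's method of comparison with a linear problem. Two of its ingredients have counterparts in \cite{EL}: the first variation prevents the excess from concentrating at $\ptl C$, and a bounded number of non-conical scales is discarded. We count those scales with the volume ratio, as Cheeger and Naber \cite{CN} do. The new difficulty is that the excess need not decay and the approximating hyperplanes may turn. We let their normals move only in a subspace of directions along which $C$ is almost invariant. By convexity such directions remain almost invariant at smaller scales, so the subspace has to be enlarged at most $n$ times. No monotonicity formula for the area is used in this argument.

The paper is organized as follows. Section~2 collects notation and basic properties of minimizers. Section~3 contains the $\eps$-regularity theorem, and Section~4 the estimate of the exceptional set. Convergence up to the boundary is proven in Section~5. Section~6 deals with small volumes and with the optimality of the exponent.

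\section{Preliminaries}

By a \emph{convex set} we mean a closed convex subset $C$ of $\rr^{n+1}$, $n\ge1$, with non-empty interior. Convergence of convex sets is local Hausdorff convergence. We write $B(x,r)$ for open balls, $B_r=B(0,r)$, $B_C(x,r)=B(x,r)\cap C$, $|E|$ for the volume and $H^s$ for Hausdorff measure. The letters $c$, $M$ denote positive constants that may change from line to line.

The \emph{tangent cone} $C_x$ at $x\in C$ is the closure of $\bigcup_{\la>0}\la(C-x)$. For a closed convex cone $K$ with vertex $0$ we let $\lin K=K\cap(-K)$. The ratio $r^{-n-1}|B_C(x,r)|$ is non-increasing in $r$, and we call $\vartheta(C)$ its limit as $r\to\infty$. For a cone, $(n+1)\vartheta$ is the solid angle.

We say that $C$ is \emph{$\kappa$-thick at $(x,r)$}, where $x\in C$, if $B_C(x,r)$ contains a ball of radius $\kappa r$. By convexity, $C$ is then $\kappa$-thick at $(x,s)$ for $s\le r$, and $\kappa/2$-thick at $(y,s)$ for $y\in B_C(x,r)$ and $s\le2r$.

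A \emph{normal} of $C$ at $y\in\ptl C$ is the outer unit normal to a supporting hyperplane at $y$. Let $\rho(x)=\dist(x,\rr^{n+1}\setminus C)$, a concave function on $C$. A \emph{nearest normal} for $x\in\intt C$ is a unit vector $\nu$ with $x+\rho(x)\nu\in\ptl C$. It is a normal at that point, and
\begin{equation}\label{eq:rho}
\rho(z)\le\rho(x)-\ip{z-x,\nu}\qquad\text{for all }z\in C.
\end{equation}
Hence, if the restriction of $\rho$ to a $C^1$ curve or hypersurface is differentiable at $x$, its derivative along a tangent vector $w$ is $-\ip{w,\nu}$.

The failure of $C$ to be a cylinder in the direction $w$ is measured by
\[
\sg_{x,r}(w)=\sup\{|\ip{w,\nu}|:\nu\text{ is a normal of $C$ at a point of }\ptl C\cap B(x,r)\},
\]
with $\sup\emptyset=0$. This is a seminorm in $w$, and it does not increase when the ball is replaced by a smaller one. It vanishes for all $r$ if and only if $C+\rr w=C$. For a subspace $L$, we let $\sg_{x,r}(L)$ be its maximum over the unit vectors of $L$. If $C_i\to C$, limits of normals of $C_i$ are normals of $C$. Conversely, a normal $\nu$ of $C$ at $y$ is a limit of normals of $C_i$ at points tending to $y$, as one sees by projecting $y+\nu$ onto $C_i$. So, for $x_i\to x$ and $s<r$,
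\begin{equation}\label{eq:sigma}
\limsup_{i\to\infty}\sg^{C_i}_{x_i,s}(w)\le\sg^C_{x,r}(w)\le\liminf_{i\to\infty}\sg^{C_i}_{x_i,r}(w).
\end{equation}

For $E\subset C$ we denote by $P_C(E,W)$ the perimeter of $E$ in $W\cap\intt C$, and $P_C(E)=P_C(E,\rr^{n+1})$. The \emph{isoperimetric profile} is $I_C(v)=\inf\{P_C(E):|E|=v\}$. We shall use the following known results.

\begin{lemma}\label{lem:known}
Let $C\subset\rr^{n+1}$ be a convex body.
\begin{enumerate}
\item \textup{\cite[\S~6]{Mil}} The function $I_C^{(n+1)/n}$ is concave.
\item \textup{\cite[Thm.~4.11]{RV}} $I_C(v)\ge c\min\{v,|C|-v\}^{n/(n+1)}$, where $c$ depends only on $n$ and on an upper bound for the quotient of the circumradius and the inradius.
\item \textup{\cite[Lemma~6.1, Prop.~6.2]{RV}} The function $p\mapsto\vartheta(C_p)$ attains its minimum $\vartheta_0$ on $\ptl C$, and $I_C(v)\le(n+1)\vartheta_0^{1/(n+1)}v^{n/(n+1)}$.
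\end{enumerate}
\end{lemma}

\begin{lemma}[{\cite[Thm.~1.1]{APPS2}, see also \cite{FI} and \cite[Ch.~6]{LRV}}]\label{lem:rigid}
Let $K$ be a convex set with $\vartheta(K)>0$, and let $F\subset K$ have volume $1$. Then $P_K(F)\ge(n+1)\vartheta(K)^{1/(n+1)}$. If equality holds, $K$ is a cone and $F$ is, up to a null set, a ball of $K$ centered at a vertex.
\end{lemma}

Let $C$ be a convex set and $U\subset\rr^{n+1}$ an open set. A set $E\subset C$ is a \emph{$\La$-minimizer in $U$} if $\mu=P_C(E,\cdot)$ is a Radon measure on $U$ and
\[
P_C(E,W)\le P_C(F,W)+\La\,|E\triangle F|
\]
whenever $F\subset C$, $W$ is open and $E\triangle F\Subset W\Subset U$. Its \emph{free boundary} $\Sg$ is the support of $\mu$ in $U$. An \emph{entire minimizer} is a $0$-minimizer in $\rr^{n+1}$. The objects attached to $E_i\subset C_i$ will be denoted by $\mu_i$, $\Sg_i$, $\rho_i$. The next three lemmata are standard, compare \cite[\S~5]{RV} and \cite{LV1}.

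\begin{lemma}\label{lem:density}
Let $E$ be a $\La$-minimizer in $B(x,r)$, with $x\in\Sg$, $\La r\le1$, and $C$ $\kappa$-thick at $(x,r)$. Then, with constants depending only on $n$ and $\kappa$,
\[
\min\{|E\cap B(x,r)|,|B_C(x,r)\setminus E|\}\ge cr^{n+1},\qquad cr^n\le\mu(B(x,r))\le Mr^n.
\]
\end{lemma}

\begin{proof}
Let $m(t)=|E\cap B(x,t)|>0$. Comparison with $E\setminus B(x,t)$ gives $\mu(B(x,t))\le m'(t)+\La m(t)$ for almost every $t<r$, and so the upper bound. For $t\le\kappa r/2$, Lemma~\ref{lem:known}(ii) in the closure of $B_C(x,r)$ yields $cm^{n/(n+1)}\le2m'+\La m$. The last term can be absorbed when $t/r$ is small, and integration gives $m(r)\ge cr^{n+1}$. The same applies to $C\setminus E$. Lemma~\ref{lem:known}(ii) then gives the lower bound for $\mu$.
\end{proof}

Thus $|\Sg|=0$. We always take the representative for which $C\cap U$ is the disjoint union of $\Sg$ and two relatively open sets, one of them $E\cap U$. Then $\Sg$ is the relative boundary of both, and it is the closure in $U$ of $\Sg\cap\intt C$.

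\begin{lemma}[{\cite[Part~III]{Mag}}]\label{lem:interior}
The set $\Sg\cap\intt C$ is a $C^{1,1/4}$ hypersurface outside a relatively closed singular set, of dimension at most $n-7$ and empty if $n\le6$. A point of it at which some blow-up of $E$ is a half-space is regular. If $\La$-minimizers $E_i$ converge to $E$ in $L^1$ near a regular interior point then, near that point, the $\Sg_i$ are eventually graphs converging to $\Sg$ in $C^{1,1/4}$.
\end{lemma}

We say that $E$ has \emph{constant mean curvature} if the regular part of $\Sg\cap\intt C$ does. This curvature is bounded by $\La$. If the $E_i$ have constant mean curvature, so has $E$, and the convergence of the graphs is smooth by elliptic estimates.

\begin{lemma}\label{lem:compact}
Let $C_i\to C$ be convex sets, and $E_i\subset C_i$ be $\La_i$-minimizers in $U$, with $\La_i\to\La$. Then a subsequence converges in $L^1_{loc}(U)$ to a $\La$-minimizer $E\subset C$. Along it, $\mu_i\to\mu$ weakly and $\Sg_i\to\Sg$ in the sense of Kuratowski in $U$.
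\end{lemma}

\begin{proof}
By Lemma~\ref{lem:density} the $\mu_i$ are locally uniformly bounded. So a subsequence converges to some $E\subset C$, and $\mu(W)\le\liminf\mu_i(W)$ for open $W$. Let $F\subset C$ agree with $E$ outside a compact set $Q\subset U$, and let $W_t=\{\dist(\cdot,Q)<t\}$. Take homotheties $h_i$, centered at an interior point of $C$ and with ratios tending to $1$, such that $C_i\cap W_1\subset h_i(C)$. The sets $F_i=h_i(F)\cap C_i$ converge to $F$ near $Q$. By the coarea formula, along a subsequence, $H^n((F_i\triangle E_i)\cap\ptl W_t)\to0$ for almost every small $t$. Comparing $E_i$ with $(F_i\cap W_t)\cup(E_i\setminus W_t)$ we get
\[
\limsup_{i\to\infty}\mu_i(W_t)\le P_C(F,\overline W_t)+\La|E\triangle F|.
\]
Hence $E$ is a $\La$-minimizer, and the choice $F=E$ gives $\mu_i\to\mu$. The convergence of the supports follows from Lemma~\ref{lem:density}.
\end{proof}

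In particular, for $x\in\Sg$ and $r_i\to0$, the sets $(E-x)/r_i$ subconverge to an entire minimizer in $C_x$, called a \emph{blow-up} of $E$ at $x$.

A general convex set may have no useful vector fields tangent to its boundary, so we work with a one-sided first variation.

\begin{lemma}\label{lem:variation}
Let $E$ be a $\La$-minimizer in $U$. Let $Y$ be a lipschitz vector field with compact support in $U$ such that $\ip{Y(y),\nu}\le0$ for all $y\in\ptl C$ and all normals $\nu$ at $y$. Then
\[
\int\divv_\Sg Y\,d\mu\le\La\int|Y|\,d\mu.
\]
\end{lemma}

\begin{proof}
Assume first that $Y$ is smooth, with flow $\varphi_t$. Along a trajectory, the derivative of $\dist(\cdot,C)$ is at most $\Lip(Y)\dist(\cdot,C)$. Hence $\varphi_t(\intt C)\subset\intt C$ for $t\ge0$. The sets $E_t=C\cap\varphi_t^{-1}(E)$ therefore satisfy, in a neighborhood $W$ of the support of $Y$,
\[
P_C(E_t,W)\le H^n\big(\varphi_{-t}(\ptl^*E\cap W\cap\intt C)\big)=\mu(W)-t\int\divv_\Sg Y\,d\mu+o(t).
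\]
Since the trajectories stay in $\intt C$, smooth approximation of the characteristic function of $E$ in $\intt C$ gives $|E_t\triangle E|\le t\int|Y|\,d\mu+o(t)$. The inequality follows.

In general, mollify $Y$ at scale $\de$ and add $M\de\,\zeta(x)(z-x)$, where $z\in\intt C$ and $\zeta\ge0$ is a cut-off function equal to $1$ near the support of $Y$. For $M$ large these fields satisfy the hypothesis. They converge uniformly to $Y$ with bounded lipschitz constants, so their tangential divergences converge weakly$^*$ in $L^\infty(\mu)$.
\end{proof}

\begin{lemma}\label{lem:isop}
An isoperimetric region $E$ of volume $0<v<|C|$ in a convex body $C$ is a $\La$-minimizer in $\rr^{n+1}$ with constant mean curvature, where $\La=I_C(v)/\min\{v,|C|-v\}$. The sets $E\cap\intt C$ and $\intt C\setminus\overline E$ are connected.
\end{lemma}

\begin{proof}
As $I_C$ is concave and non-negative, $I_C(w)\ge I_C(v)-\La|w-v|$, which gives the minimality. The mean curvature is constant by the first variation formula. Connectedness follows as in \cite[Thm.~4.6]{RV}: $I_C$ is strictly subadditive by Lemma~\ref{lem:known}(i), while the perimeter is additive over components by Lemma~\ref{lem:interior}.
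\end{proof}

\section{Flatness of free boundaries in convex sets}

Let $E$ be a $\La$-minimizer in $B(x,r)$, with $x\in\Sg$. We say that $E$ is \emph{$\eps$-flat in $B(x,r)$} if $\La r\le\eps$ and, for some unit vector $e$,
\[
\sg_{x,r}(e)\le\eps,\qquad|\ip{y-x,e}|\le\eps r\quad\text{for all }y\in\Sg\cap B(x,r).
\]
We say that $x$ is a \emph{flat point} if, for every $\eps>0$, this happens for arbitrarily small radii $r$. In this section we prove that flatness in one ball propagates to all smaller scales. The model is a \emph{half-cylinder}, that is, a set $K\cap\{\ip{\cdot,e}<0\}$ in a convex set $K$ with $K+\rr e=K$.

\begin{remark}\label{rem:flat}
Two facts follow from \eqref{eq:sigma} and Lemma~\ref{lem:compact}.

(a) In the situation of that lemma, if $E$ is $\eps$-flat in $B(x,r)$ and $\Sg_i\ni x_i\to x$, then $E_i$ is $3\eps$-flat in $B(x_i,r/2)$ for large $i$.

(b) Let $C_i$ be $\kappa$-thick at $(0,1)$ and $E_i$ be $\eps_i$-flat in $B_{R_i}$, with $R_i\to\infty$ and $\eps_iR_i\to0$. Then a subsequence converges to a half-cylinder. Indeed, the limit convex set is invariant along some $e$, and the limit free boundary contains $0$ and lies in $e^\perp$.

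Consequently, $x$ is flat if and only if some blow-up at $x$ is a half-cylinder. In $\intt C$ the flat points are the regular ones.
\end{remark}

We begin with the linear problem. The use of Caffarelli's theorem to bound homogeneity exponents in convex cones is borrowed from Beck and Jerison \cite{BJ}.

\begin{lemma}\label{lem:harmonic}
Let $D\subset\rr^n$ be an open convex cone with vertex $0$, and let $u\in W^{1,2}(D\cap B_{1/2})$ satisfy $\int_D\ip{\nabla u,\nabla\phi}=0$ for all $\phi\in C^\infty_c(B_{1/2})$. Then there is a function $\ell(x)=\ell_0+\ip{b,x}$, with $b\in\lin\overline D$, such that
\[
\lim_{\theta\to0}\theta^{-n-2}\int_{D\cap B_\theta}(u-\ell)^2=0.
\]
\end{lemma}

\begin{proof}
The case $n=1$ is trivial. For $n\ge2$ we expand $u$ in Neumann eigenfunctions of the connected lipschitz domain $D\cap\mathbb S^{n-1}$. Separation of variables and the finiteness of the energy give $u=\ell_0+\sum_jh_j$, where the terms are orthogonal on each sphere and $h_j$ is a weak solution of the same Neumann problem in $D$, homogeneous of some positive degree. The terms of degree larger than $1$ do not contribute to the limit, by orthogonality and dominated convergence. So it suffices to show that a solution $h\ne0$, homogeneous of degree $0<m\le1$, has the form $\ip{b,x}$ with $b\in\lin\overline D$.

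Let $\gamma$ be the standard Gaussian measure and $\gamma_D$ its normalized restriction to $D$. Testing with $e^{-|x|^2/2}$ and $he^{-|x|^2/2}$, and using $\ip{x,\nabla h}=mh$, we get $\int h\,d\gamma_D=0$ and $\int|\nabla h|^2d\gamma_D=m\int h^2d\gamma_D$. By Caffarelli's contraction theorem \cite{Caf}, there is a $1$-lipschitz map $T$ that pushes $\gamma$ forward to $\gamma_D$. Approximating $h$ by smooth functions we see that $g=h\circ T$ lies in $W^{1,2}(\gamma)$, with $|\nabla g|\le|\nabla h|\circ T$. The Gaussian Poincar\'e inequality gives
\[
\int h^2d\gamma_D=\int g^2d\gamma\le\int|\nabla g|^2d\gamma\le\int|\nabla h|^2d\gamma_D=m\int h^2d\gamma_D.
\]
So equality holds throughout. Then $g$ is linear and $|\nabla h|$ is constant. Since $\Delta|\nabla h|^2=2|D^2h|^2$, we have $h=\ip{b,x}$. The equation now says that the characteristic function of $D$ has zero derivative along $b$, that is, $b\in\lin\overline D$.
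\end{proof}

In the next two results we assume that
\begin{equation}\label{eq:standing}
C\text{ is $\kappa$-thick at }(0,1),\quad E\text{ is a $\La$-minimizer in }B_1,\quad\La\le1,\quad0\in\Sg.
\end{equation}
These conditions are preserved by dilations of factor larger than $1$. We write $\sg_r=\sg_{0,r}$, $\Theta(r)=r^{-n-1}|C\cap B_r|$, and
\[
a(r,e)=\min_{t\in\rr}\Big(r^{-n-2}\int_{B_r}(\ip{x,e}-t)^2d\mu\Big)^{1/2}.
\]
For a subspace $L\ne\{0\}$, let $a(r,L)$ be the \emph{minimum} of $a(r,e)$ over the unit vectors of $L$. Clearly
\begin{equation}\label{eq:trivial}
a(s,L)\le(r/s)^{(n+2)/2}a(r,L)\qquad\text{for }s\le r.
\end{equation}
Moreover, Lemma~\ref{lem:density} applied at a point $y\in\Sg\cap B_1$ gives
\begin{equation}\label{eq:height}
\int_{B_1}(\ip{x,e}-t)^2d\mu\ge c\,\min\{|\ip{y,e}-t|,1-|y|\}^{n+2}.
\end{equation}

\begin{lemma}\label{lem:step}
Given $\kappa,\tau>0$, there is $\de=\de(n,\kappa,\tau)\in(0,1/2)$ with the following property. Assume \eqref{eq:standing}, and let $L\neq\{0\}$ be a subspace such that
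\begin{enumerate}
\item $a(1,L)\le\de$ and $\sg_1(L)+\La\le\de\,a(1,L)$,
\item $\sg_{1/2}(w)\ge\tau|w|$ for all $w\in L^\perp$,
\item $\Theta(1/2)-\Theta(1)\le\de$.
\end{enumerate}
Then $a(\theta,L)\le a(1,L)$ for some $\theta\in[\de,1/2]$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples $E_i\subset C_i$ with $\de_i\to0$. After rotating and taking a subsequence, $L$ is fixed and $a_i=a(1,L)$ is attained at a fixed vector $e\in L$, with constant $t_i$. By \eqref{eq:trivial}, $a_i>0$. Let
\[
u_i=(\ip{x,e}-t_i)/a_i,\qquad\text{so that}\quad\int_{B_1}u_i^2\,d\mu_i=1.
\]
We may assume that $C_i\to C$ and $E_i\to E$ as in Lemma~\ref{lem:compact}. In this proof $\nabla$ is the tangential gradient and $\sg^i=\sg^{C_i}_1(L)$.

\emph{Step 1. The limit.} By (iii), the convex sets $C\cap B_1\subset(2C)\cap B_1$ have the same volume, so they coincide. Hence $C$ agrees in $B_1$ with a convex cone $K$. By (i), (ii) and \eqref{eq:sigma}, the kernel of $\sg_1^K$ is $L$, that is, $\lin K=L$. Thus $D=e^\perp\cap\intt K$ is an open convex cone of $e^\perp$ with $\lin\overline D=L\cap e^\perp$. By \eqref{eq:height}, $a_iu_i\to0$ on $\Sg_i$, locally uniformly in $B_1$, and so $t_i\to0$. Hence $0\in\Sg\subset e^\perp$, and $E$ is one of the two halves of $K$ in $B_1$. It follows that $\mu_i$ converges to the restriction of $H^n$ to $D$. By Lemma~\ref{lem:interior}, in compact subsets of $B_1\cap\intt K$ the $\Sg_i$ are graphs over $D$ tending to $0$ in $C^1$. Also
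\begin{equation}\label{eq:strip}
\lim_{s\to0}\limsup_{i\to\infty}\mu_i(B_{3/4}\cap\{\rho_i<s\})=0.
\end{equation}

\emph{Step 2. The equation.} Let $B(z_i,\kappa)\subset C_i\cap B_1$ and $W_i(x)=z_i-x$. Then $\ip{W_i,\nu}\le-\kappa$ for all normals of $C_i$. If $\phi$ is lipschitz with compact support in $B_1$, the fields $\pm\phi\,e+\kappa^{-1}\sg^i|\phi|W_i$ are admissible in Lemma~\ref{lem:variation}. Since $\divv_{\Sg_i}(\phi\,e)=a_i\ip{\nabla\phi,\nabla u_i}$, we get from (i)
\begin{equation}\label{eq:weak}
\Big|\int\ip{\nabla\phi,\nabla u_i}\,d\mu_i\Big|\le M\de_i\int(|\phi|+|\nabla\phi|)\,d\mu_i.
\end{equation}
Taking $\phi=\zeta^2u_i$ for a cut-off function $\zeta$, and using Young's inequality,
\begin{equation}\label{eq:cacc}
\int_{B_{3/4}}|\nabla u_i|^2d\mu_i\le M.
\end{equation}

\emph{Step 3. There is no concentration at $\ptl C_i$.} Let $s\le\kappa/4$. Let $x\in\Sg_i\cap B_{3/4}$ be a regular interior point with $\rho_i(x)<s$ at which $\nabla\rho_i$ exists. Let $\nu$ be a nearest normal for $x$, and $N$ the unit normal to $\Sg_i$ at $x$. Since $|N-\ip{N,e}e|=a_i|\nabla u_i|$, we have $|\ip{\nu,N}|\le\sg^i+a_i|\nabla u_i|$. So, by \eqref{eq:rho} and for large $i$,
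\begin{align*}
\ip{\nabla\rho_i,W_i}&=-\ip{\nu,W_i}+\ip{\nu,N}\ip{N,W_i}\\
&\ge\tfrac34\kappa-2\sg^i-2a_i|\nabla u_i|\ge\tfrac12\kappa-Ma_i^2|\nabla u_i|^2.
\end{align*}
Let $\psi=\zeta^2u_i^2$, where now $\zeta$ equals $1$ on $B_{1/2}$ and is supported in $B_{3/4}$. By \eqref{eq:cacc}, $\int(\psi+|\nabla\psi|)\,d\mu_i\le M$. Lemma~\ref{lem:variation}, applied to the field $\psi\min\{\rho_i,s\}W_i$, which vanishes on $\ptl C_i$, gives
\[
\frac\kappa2\int_{\{\rho_i<s\}}\psi\,d\mu_i\le Ms+M\int a_i^2\psi\,|\nabla u_i|^2d\mu_i.
\]
As $a_i^2\psi\to0$ uniformly on $\Sg_i$, we conclude that
\begin{equation}\label{eq:noconc}
\limsup_{i\to\infty}\int_{B_{1/2}\cap\{\rho_i<s\}}u_i^2\,d\mu_i\le Ms.
\end{equation}

\emph{Step 4. Conclusion.} Regard the $u_i$ as functions on compact subsets of $D\cap B_{3/4}$ by means of the graphs. By \eqref{eq:cacc}, a subsequence converges, weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$, to some $u\in W^{1,2}(D\cap B_{3/4})$. For $\phi\in C_c^\infty(B_{1/2})$, the contribution of $\{\rho_i<s\}$ to the left side of \eqref{eq:weak} is small with $s$, by \eqref{eq:strip}, \eqref{eq:cacc} and Schwarz's inequality. Hence $u$ satisfies the hypothesis of Lemma~\ref{lem:harmonic}. So there are $\ell=\ell_0+\ip{b,x}$, with $b\in L\cap e^\perp$, and $\theta<1/2$ such that
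\[
\lim_{i\to\infty}\theta^{-n-2}\int_{B_\theta}(u_i-\ell)^2d\mu_i=\theta^{-n-2}\int_{D\cap B_\theta}(u-\ell)^2<1,
\]
where the equality uses \eqref{eq:strip} and \eqref{eq:noconc}. Now $a_i(u_i-\ell)$ differs by a constant from $\ip{x,e-a_ib}$, and $e-a_ib\in L$ has length at least $1$. Therefore $a(\theta,L)\le a_i$ for $E_i$ when $i$ is large, a contradiction.
\end{proof}

\begin{proposition}\label{prop:induction}
Given $\kappa,\eta>0$ and $1\le k\le n+1$, there is $\eps_k=\eps_k(n,\kappa,\eta)>0$ with the following property. Assume \eqref{eq:standing} and
\[
a(1,L)+\sg_1(L)+\La\le\eps_k
\]
for some $k$-dimensional subspace $L$. Then for every $0<r\le1$ there is a unit vector $e$ with $a(r,e)+\sg_r(e)\le\eta$.
\end{proposition}

\begin{proof}
We use downward induction on $k$. Let $\tau=1$ if $k=n+1$ and $\tau=\eps_{k+1}/2$ otherwise. Let $\de$ be given by Lemma~\ref{lem:step}, and write $\eps$ for the number $\eps_k$ to be chosen. Let $r_*$ be the supremum of the $r\in(0,1]$ such that $\sg_{r/2}(w)<\tau$ for some unit vector $w\in L^\perp$, with $r_*=0$ if there are none. In particular $r_*=0$ when $k=n+1$. Hypothesis (ii) of Lemma~\ref{lem:step} holds at every scale $r\in(r_*,1]$, and $\sg_r(L)+\La r\le\eps$ at every scale.

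We claim that, for $\eps$ small and some $M=M(n,\de)$,
\begin{equation}\label{eq:claim}
a(r,L)\le M\eps\qquad\text{for all }r\in(0,1]\text{ with }r\ge r_*/4.
\end{equation}
Put $r_0=1$ and define $r_{j+1}$ as long as $r_j>r_*$. If $\eps/\de\le a(r_j,L)\le\de$ and $\Theta(r_j/2)-\Theta(r_j)\le\de$, Lemma~\ref{lem:step} provides $r_{j+1}\in[\de r_j,r_j/2]$ with $a(r_{j+1},L)\le a(r_j,L)$. Otherwise let $r_{j+1}=r_j/2$. Since $\Theta$ is monotone with values in $[0,|B_1|]$, at most $J=|B_1|/\de$ indices satisfy $\Theta(r_j/2)-\Theta(r_j)>\de$. Let $q=2^{(n+2)/2}$ and $g_j=\max\{a(r_j,L),q\eps/\de\}$. By \eqref{eq:trivial}, as long as $g_j\le\de$, we have $g_{j+1}\le qg_j$ for those indices and $g_{j+1}\le g_j$ for all the others. So, if $q^{J+1}\eps/\de\le\de$, then $g_j\le q^{J+1}\eps/\de$ for all $j$. Now \eqref{eq:claim} follows from \eqref{eq:trivial} and $r_{j+1}\ge\de r_j$.

If $(M+1)\eps\le\eta$, this gives the conclusion for $r\ge r_*/4$, and we are done when $r_*=0$. Otherwise let $r'=r_*/4$. There is a unit vector $w\in L^\perp$ with $\sg_{r'}(w)<\tau$. The subspace $L'=L\oplus\rr w$ satisfies
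\[
a(r',L')+\sg_{r'}(L')+\La r'\le(M+1)\eps+\tau\le\eps_{k+1}
\]
if $\eps$ is small. The induction hypothesis, applied at scale $r'$, covers the radii $r\le r'$.
\end{proof}

\begin{theorem}\label{thm:eps}
Given $\kappa,\eta>0$, there is $\eps=\eps(n,\kappa,\eta)>0$ with the following property. Let $C\subset\rr^{n+1}$ be a convex set, $\kappa$-thick at $(x,r)$, and let $E\subset C$ be a $\La$-minimizer which is $\eps$-flat in $B(x,r)$. Then $E$ is $\eta$-flat in $B(y,s)$ for all $y\in\Sg\cap B(x,r/2)$ and all $0<s\le r/4$.
\end{theorem}

\begin{proof}
Rescale $B(y,r/2)$ to $B_1$. Then \eqref{eq:standing} holds with $\kappa/2$. If $L$ is the line spanned by the direction of flatness, the upper bound in Lemma~\ref{lem:density} gives $a(1,L)+\sg_1(L)+\La\le M\eps$. Given $\eta'>0$, Proposition~\ref{prop:induction} provides, for $\eps$ small and each $t\le1$, a vector $e$ with $a(t,e)+\sg_t(e)\le\eta'$. We apply \eqref{eq:height}, at scale $t$, to the points of $\Sg\cap B_{t/2}$, which include $0$. It shows that $E$ is $\eta$-flat in $B_{t/2}$ if $\eta'$ and $\eps$ are small enough.
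\end{proof}

\section{The set of non-flat points}

We now estimate the set $Z(E)$ of the points of $\Sg$ which are not flat. We use Federer's dimension reduction, see \cite[Appendix~A]{Sim}, blowing up the ambient space first as in \cite{FMS}.

\begin{lemma}\label{lem:cones}
Let $F$ be an entire minimizer in a convex cone $K$, and let $x\in\lin K$ lie in its free boundary. Then every blow-up of $F$ at $x$ is a cone. If $F$ is itself a cone with vertex $0$, the blow-up is invariant along $x$.
\end{lemma}

\begin{proof}
The fields $\pm\zeta(|y-x|)(y-x)$ are orthogonal to all normals of $K$ at $y$, so the first variation vanishes on them by Lemma~\ref{lem:variation}. These are the only fields needed for the monotonicity identity centered at $x$ \cite[\S~17]{Sim}. By Lemma~\ref{lem:compact} a blow-up has constant density ratio. Hence its normal is orthogonal to the position vector almost everywhere, and it is a cone. If $F$ is a cone, $(F-x)/r$ is invariant under $y\mapsto(1+rt)y+tx$, and these maps tend to the translation by $tx$ as $r\to0$.
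\end{proof}

The following lemma is essentially due to Leonardi and Vianello \cite{LV1}. We include a short proof.

\begin{lemma}\label{lem:lowdim}
Let $n\le2$, and let $F$ be an entire minimizer in a convex cone $K\subset\rr^{n+1}$. If $F$ is a cone and $0$ lies in its free boundary $\Sg$, then $F$ is a half-cylinder.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:interior} we may assume $K\ne\rr^{n+1}$. The smooth minimal cone $\Sg\cap\intt K$ has dimension at most $2$, so it is totally geodesic. Each component is therefore of the form $S=e^\perp\cap\intt K$. Let $F_0=K\cap\{\ip{\cdot,e}<0\}$. In every ball the perimeter of $F\triangle F_0$ is that of $F$ minus that of $F_0$. Comparing $F$ with $F\triangle F_0\triangle G$, for a competitor $G$ of $F_0$, we see that $F_0$ is an entire minimizer.

The set $S$ is a ray or a convex sector. Apply Lemma~\ref{lem:variation} to $F_0$ and $Y=\zeta w$, where $\zeta\ge0$ and $w\in K$. By the divergence theorem, $\ip{w,\xi}\le0$ for each outer conormal $\xi$ of $S$. Thus $K\subset\overline S+\rr e$. If this inclusion were strict, there would be a ball $Q$ of $S$ and $t\in\rr$ with $(Q+te)\cap K=\emptyset$. Since $n\le2$, there is a compactly supported lipschitz function $g$ on $e^\perp$ with $g=t$ on $Q$ and $\int|\nabla g|^2<H^n(Q)$. Replacing $F_0$ by the subgraph of $g$ in $K$ would change the perimeter by at most $\frac12\int|\nabla g|^2-H^n(Q)<0$. Hence $K=\overline S+\rr e$.

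If there were a second component, with normal $e'$, then $K$ would be invariant along $e$ and $e'$. The orthogonal projection of an interior point of $K$ onto $\{e,e'\}^\perp$ would lie in both components. So $S$ is the only one.
\end{proof}

\begin{theorem}\label{thm:dim}
Let $E$ be a $\La$-minimizer in a convex set of $\rr^{n+1}$. Then $Z(E)$ is empty if $n\le2$, and has Hausdorff dimension at most $n-3$ if $n\ge3$.
\end{theorem}

\begin{proof}
If $n\le2$, blow up at a point of $\Sg$ and then again at $0$. The result is a blow-up of $E$ by a diagonal argument, and a half-cylinder by Lemmata~\ref{lem:cones} and \ref{lem:lowdim}.

Let $n\ge3$ and $s>n-3$. We claim that, if $Q\subset Z(E)$ and $H^s(Q)>0$, then some blow-up $F$ at some point of $Q$ satisfies $H^s(Z(F))>0$. Let $Q_k$ be the set of $x\in Q$ such that $E$ is not $1/k$-flat in $B(x,r)$ for any $r\le1/k$. Some $Q_k$ has positive measure. By the density theorem for the Hausdorff content $H^s_\infty$, there are $x\in Q_k$ and $r_i\to0$ with $H^s_\infty(Q_k\cap B(x,r_i))\ge cr_i^s$. Along a subsequence, $(E-x)/r_i\to F$, and the closures of $B_1\cap(Q_k-x)/r_i$ converge to a compact set of content at least $c$. This set is contained in $Z(F)$ by Remark~\ref{rem:flat}(a), and the claim follows.

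Call $(K,F)$ \emph{bad} if $F$ is an entire minimizer in the convex cone $K$ and $H^s(Z(F))>0$. If $H^s(Z(E))>0$, bad pairs exist. Fix $K$, among the cones occurring in bad pairs, with $L=\lin K$ of maximal dimension. For $x\in K\setminus L$ we have $\lin K_x\supset L\oplus\rr x$. So, by the claim, $H^s(Z(F)\setminus L)=0$ whenever $(K,F)$ is bad. Blowing up at a point of $L$ we get bad pairs $(K,F)$ in which $F$ is a cone. Choose one for which the subspace $T\subset L$ of directions of invariance of $F$ has maximal dimension. By the claim and Lemma~\ref{lem:cones}, $H^s(Z(F)\setminus T)=0$. Hence $H^s(Z(F)\cap T)>0$, so that $\dim T\ge n-2$ and $0\in Z(F)$.

Thus $K=K'\times\rr^{n-2}$ and $F=F'\times\rr^{n-2}$, with $K'\subset\rr^3$. Comparison in long cylinders shows as usual that $F'$ is an entire minimizer in $K'$. By Lemma~\ref{lem:lowdim}, $F$ is a half-cylinder, which contradicts $0\in Z(F)$.
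\end{proof}

\begin{remark}\label{rem:C1}
If $C_x$ is a half-space, the even reflection of a blow-up at $x$ minimizes perimeter in $\rr^{n+1}$, and so is a half-space when $n\le6$. Hence $Z(E)$ is also empty when $n\le6$ and $\ptl C$ is of class $C^1$.
\end{remark}

The bound $n-3$ is optimal. The stability of the next example was proven in \cite{LV3}, and its analogues in higher dimensional circular cones were calibrated in \cite{Via}.

\begin{proposition}\label{prop:cone}
Let $K=\{x\in\rr^4:x_1\ge\eps|x|\}$ and $F=K\cap\{x_4<0\}$. If $\eps>0$ is small and $n\ge3$, then $F\times\rr^{n-3}$ is an entire minimizer in $K\times\rr^{n-3}$, and no point of $\{0\}\times\rr^{n-3}$ is flat.
\end{proposition}

\begin{proof}
Let $x'=(x_1,x_2,x_3,0)$ and
\[
Y=\eps x_4\Big(\frac{3x'}{|x|^2}+\frac{2e_1}{|x|}\Big),\qquad\xi=Y+(1-|Y|^2)\,e_4.
\]
For $\eps\le1/5$ we have $|\xi|\le1$, and $\xi=e_4$ on $\{x_4=0\}$. Where $x_4>0$,
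\[
\divv Y=\eps x_4\Big(\frac9{|x|^2}-\frac{6|x'|^2}{|x|^4}-\frac{2x_1}{|x|^3}\Big)\ge\frac{\eps x_4}{|x|^2},\qquad\big|\ptl_4|Y|^2\big|\le\frac{M\eps^2x_4}{|x|^2},
\]
so $\divv\xi\ge0$ for small $\eps$. The vector $m=\eps x/|x|-e_1$ is an outer normal to $\ptl K$, with $\ip{x',m}\le0$ and $\ip{e_1,m}=\eps^2-1$. So, on $\ptl K\cap\{x_4>0\}$,
\[
\ip{\xi,m}\le\frac{\eps x_4}{|x|}\,(2\eps^2-1)\le0.
\]
Both $\divv\xi$ and $\ip{\xi,m}$ are odd in $x_4$. If $G\subset K$ and $G\triangle F\Subset B_R$, then $x_4(\chi_G-\chi_F)\ge0$, and the divergence theorem gives
\[
P_K(G,B_R)-P_K(F,B_R)\ge\int_K(\chi_G-\chi_F)\divv\xi-\int_{\ptl K}(\chi_G-\chi_F)\frac{\ip{\xi,m}}{|m|}\ge0.
\]
The singularity of the bounded field $\xi$ at $0$ does not contribute. The same field works in the product. At a point of $\{0\}\times\rr^{n-3}$ the product is its own blow-up, and it is not a half-cylinder since $K$ is not invariant along $e_4$.
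\end{proof}

\section{Convergence of isoperimetric regions up to the boundary}

In this section we pass from flatness at all scales to H\"older parametrizations, in the spirit of Reifenberg's theorem \cite{Rei}. They are built from the flow of a vector field that is tangent to the free boundary and points away from $\ptl C$.

\begin{theorem}\label{thm:conv}
Let $C_i\subset\rr^{n+1}$ be convex bodies converging in Hausdorff distance to a convex body $C$. Let $E_i\subset C_i$ be $\La$-minimizers in an open set $U$, with constant mean curvature, converging to $E$ in $L^1_{loc}(U)$. Let $A\subset U$ be a compact set disjoint from $Z(E)$, and let $0<\alpha<1$. Then there are an open neighborhood $V$ of $A$ and, for large $i$, homeomorphisms $\Phi_i:C\to C_i$ such that
\begin{enumerate}
\item $\|\Phi_i-\id\|_{C^{0,\alpha}(C)}+\|\Phi_i^{-1}-\id\|_{C^{0,\alpha}(C_i)}\to0$,
\item $\Phi_i^{-1}(E_i)\cap V=E\cap V$ and $\Phi_i^{-1}(\Sg_i)\cap V=\Sg\cap V$,
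\item $\Sg_i\cap V\cap\intt C_i$ and $\Sg\cap V\cap\intt C$ are smooth hypersurfaces,
\item $\Sg\cap V$ is a topological manifold with boundary $\Sg\cap V\cap\ptl C$.
\end{enumerate}
\end{theorem}

We keep these hypotheses until the end of the proof. The index $i=\infty$ refers to the limit, and ``large $i$'' includes it. Let $A_t=\{\dist(\cdot,A)<t\}$, and let $b_i$ be the signed distance to $\Sg_i$ on $C_i\cap U$, negative on $E_i$.

\begin{lemma}\label{lem:distance}
Given $\beta>0$ and $T>1$, there is $r_0>0$ such that the following holds for large $i$. If $x\in A_{r_0}$, $0<\rho_i(x)<r_0$ and $|b_i(x)|<T\rho_i(x)$, then $b_i$ is smooth near $x$ and
\[
\rho_i(x)\,|D^2b_i(x)|\le\beta,\qquad|\ip{\nabla b_i(x),\nu}|\le\beta
\]
for every nearest normal $\nu$ of $C_i$ for $x$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $x_j$, with indices $i_j\to\infty$, such that $\dist(x_j,A)\to0$ and $t_j=\rho_{i_j}(x_j)\to0$. Let $y_j\in\Sg_{i_j}$ be nearest to $x_j$. We may assume that $y_j$ converges to a point of $A\cap\Sg$, which is flat. The bodies $C_i$ are uniformly thick at all points and all scales less than $1$. So Remark~\ref{rem:flat}(a) and Theorem~\ref{thm:eps} show that, for any $\eta,R>0$, the set $E_{i_j}$ is $\eta$-flat in $B(y_j,Rt_j)$ for large $j$.

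Rescale by $y\mapsto(y-y_j)/t_j$. By Remark~\ref{rem:flat}(b), a subsequence converges to a half-cylinder $K\cap\{\ip{\cdot,e}<0\}$, and the images of $x_j$ converge to a point $\bar x\in K$ at distance $1$ from $\ptl K$. The point of $K\cap e^\perp$ nearest to $\bar x$ is $0$. Since $K$ is invariant along $e$, it follows that $\bar x\in\rr e$ and $B_1\subset K$. By Lemma~\ref{lem:interior}, the rescaled free boundaries converge smoothly to $e^\perp$ in $B_{1/2}$. For points close to $\bar x$ the distance to them is attained in this ball. Hence the rescaled functions $b_{i_j}$ are smooth near $\bar x$ and converge there in $C^2$ to $\ip{\cdot,e}$. The nearest normals subconverge to a normal of $K$, which is orthogonal to $e$. This contradicts the choice of $x_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Take $z$ and $0<d<R$ with $B(z,d)\subset C_i\subset B(z,R)$ for large $i$. Fix $\gamma\in(0,1)$ with $(1-\gamma)^2>\alpha$. Let $r_0$ be given by Lemma~\ref{lem:distance} for $\beta=\gamma d/(8R)$ and $T=2e^{1/\beta}$, and so small that $A_{(T+2)r_0}\Subset U$. The constants $M$ below do not depend on $i$.

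By Lemma~\ref{lem:distance}, $\Sg_i$ is smooth in $A_{r_0}\cap\{0<\rho_i<r_0\}$. The singular points of $\Sg$ in $\{\rho\ge r_0\}$ form a relatively closed subset of $U$ disjoint from $A$. So there is $r_1\le r_0/3$ such that $\Sg$ is smooth in $A_{2r_1}\cap\intt C$. In compact subsets of this set $\Sg_i\to\Sg$ smoothly. This proves (iii) with $V=A_{r_1/4}$.

\emph{Step 1. The vector fields.} Let $\zeta:\rr\to[0,1]$ be lipschitz, equal to $1$ on $[0,r_0/3]$ and to $0$ on $[2r_0/3,\infty)$. On $\intt C_i$ we define $W(x)=z-x$ and
\begin{gather*}
\chi_i=\zeta\big(\max\{\dist(\cdot,A),\rho_i\}\big)\,\big(1-\beta\log^+(|b_i|/\rho_i)\big)_+,\\
X_i=W-\chi_i\ip{W,\nabla b_i}\nabla b_i.
\end{gather*}
Lemma~\ref{lem:distance} applies on a neighborhood of the support of $\chi_i$, and $|\nabla\chi_i|\le M+2\beta/\rho_i$. So $X_i$ is locally lipschitz and, almost everywhere,
\begin{equation}\label{eq:X}
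|X_i|\le R,\qquad|DX_i|\le M+\frac{4R\beta}{\rho_i}=M+\frac{\gamma d}{2\rho_i}.
\end{equation}
By \eqref{eq:rho}, nearest normals satisfy
\begin{equation}\label{eq:inward}
-\ip{X_i,\nu}\ge d-\rho_i-R\beta\ge d/2\qquad\text{where }\rho_i\le d/4.
\end{equation}
The field $X_i$ is tangent to $\Sg_i$ in $A_{r_0/3}\cap\{0<\rho_i<r_0/3\}$. Moreover $X_i\to X_\infty$ uniformly on compact subsets of $\intt C$. Indeed $\rho_i\to\rho$ uniformly and, in the region of Lemma~\ref{lem:distance}, $b_i\to b_\infty$ locally uniformly with locally bounded second derivatives.

\emph{Step 2. The flows.} By \eqref{eq:inward}, the flow $\varphi^i_t$ of $X_i$ is defined on $\intt C_i$ for all $t\ge0$, and $\rho_i(\varphi^i_t(x))\ge dt/2$ for $t\le1/2$. Let $x\ne y$ and $\de(t)=|\varphi^i_t(x)-\varphi^i_t(y)|$. As $\rho_i$ is concave, the same lower bound holds on the segment joining these two points. So \eqref{eq:X} gives
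\[
|\de'(t)|\le\min\{2R,\,(M+\gamma/t)\,\de(t)\},\qquad0<t\le1/2.
\]
Let $t_1=\de(0)/(4R)\le1/2$. On $[0,t_1]$ the function $\de$ changes by a factor of at most $2$, by the first bound. On $[t_1,1/2]$ it changes by a factor of at most $Mt_1^{-\gamma}$, by the second. Hence $M^{-1}\de(0)^{1+\gamma}\le\de(t)\le M\de(0)^{1-\gamma}$ and so, for $0\le t\le1/2$,
\begin{equation}\label{eq:holder}
|\varphi^i_t(x)-\varphi^i_t(y)|\le M|x-y|^{1-\gamma},\qquad|x-y|\le M|\varphi^i_t(x)-\varphi^i_t(y)|^{1-\gamma}.
\end{equation}
Thus $\varphi^i_t$ extends continuously to $C_i$ with the same estimates. The trajectory of a point of $\ptl C_i$ is, for $t>0$, an integral curve of $X_i$ in $\intt C_i$.

\emph{Step 3. The interior.} Fix $s>0$ with $s\le d/16$ and $4Rs/d\le r_1/8$. In a neighborhood of $\overline A_{r_1}\cap\{\rho\ge s\}$, $\Sg_i$ is the normal graph over $\Sg$ of a function tending smoothly to $0$. Cutting off the normal displacement, we obtain diffeomorphisms $G_i$ of $\rr^{n+1}$, tending to $G_\infty=\id$ in $C^1$, such that $b_i\circ G_i$ and $b_\infty$ have the same sign (negative, zero or positive) on $A_{r_1}\cap\{\rho\ge s\}$. Define on $C_i$
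\[
f_i=\max\{\rho_i/2,\ 2\,\rho\circ G_i^{-1}-s\}.
\]
For large $i$, the function $f_i$ is $3$-lipschitz and vanishes exactly on $\ptl C_i$, and
\[
\{f_i\ge s\}=G_i(\{\rho\ge s\}),\qquad\Gamma_i:=\{f_i=s\}=G_i(\{\rho=s\}).
\]
In $\{f_i\le2s\}$ it increases along $\varphi^i_t$ at rate at least $d/4$. For $\rho_i/2$ this is \eqref{eq:inward}. The second function in the maximum matters only where $s/2\le\rho\circ G_i^{-1}\le3s/2$. There the curves $G_i^{-1}(\varphi^i_t(x))$ have velocity $X_\infty+o(1)$, uniformly, and we use \eqref{eq:inward} for $i=\infty$.

\emph{Step 4. The collars.} The trajectory of a point $x$ of $Q_i=\{f_i\le s\}$ meets $\Gamma_i$ exactly once, at a point $\pi_i(x)$ and at a time $t(x)\le4s/d\le1/2$. Its length up to that time is at most $r_1/8$. We claim that
\[
\Xi_i=(\pi_i,f_i):Q_i\to\Gamma_i\times[0,s]
\]
is a bijection, and that $\Xi_i$ and $\Xi_i^{-1}$ are $(1-\gamma)$-H\"older, uniformly in $i$.

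The backward trajectory of a point of $\Gamma_i$ converges in finite time to a point of $\ptl C_i$, and by continuity it is the trajectory of that point. So $\Xi_i$ is onto. Let $x,y\in Q_i$, with $t=t(x)\le t(y)$. By \eqref{eq:holder}, $f_i(\varphi^i_t(y))\ge s-M|x-y|^{1-\gamma}$. Hence $t(y)-t$, and then $|\pi_i(x)-\pi_i(y)|$, are at most $M|x-y|^{1-\gamma}$. For the inverse, let $y'=\varphi^i_{t(y)-t}(y)$, so that $\varphi^i_t(y')=\pi_i(y)$. By \eqref{eq:holder}, $|x-y'|\le M|\pi_i(x)-\pi_i(y)|^{1-\gamma}$. Also
\[
|y-y'|\le M\big(f_i(y')-f_i(y)\big)\le M\big(|x-y'|+|f_i(x)-f_i(y)|\big).
\]
These two inequalities complete the proof of the claim.

\emph{Step 5. The homeomorphisms.} Define
\[
\Phi_i=G_i\ \text{ on }\{\rho\ge s\},\qquad\Phi_i=\Xi_i^{-1}\circ(G_i\times\id)\circ\Xi_\infty\ \text{ on }Q_\infty.
\]
Both definitions agree on $\Gamma_\infty$, and give a bijection from $C$ to $C_i$. Splitting segments at $\Gamma_\infty$ or $\Gamma_i$, we see that $\Phi_i$ and $\Phi_i^{-1}$ are uniformly H\"older of exponent $(1-\gamma)^2>\alpha$. For $x\in Q_\infty\cap\intt C$, the point $\Phi_i(x)$ is reached by following $X_i$ backwards from $G_i(\pi_\infty(x))$ until $f_i=f_\infty(x)$. Since $X_i\to X_\infty$ and $f_i\to f_\infty$ locally uniformly in $\intt C$, we get $\Phi_i(x)\to x$. By equicontinuity $\Phi_i-\id$, and hence $\Phi_i^{-1}-\id$, tends uniformly to $0$. Interpolation between $C^0$ and $C^{0,(1-\gamma)^2}$ proves (i).

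Let $x\in V\cap Q_\infty$. The trajectories from $x$ to $\pi_\infty(x)$ and from $\Phi_i(x)$ to $G_i(\pi_\infty(x))$ stay in $A_{r_1}$, within the regions where $X_\infty$ and $X_i$ are tangent to the free boundaries. So the signs of $b_\infty$ and $b_i$ are constant along them. This includes an initial point on the boundary of the body, because the sets $\{b_i<0\}$ and $\{b_i>0\}$ are relatively open and $\Sg_i\cap\intt C_i$ is dense in $\Sg_i$. Together with the choice of $G_i$, this proves (ii).

Finally, let $p\in\Sg\cap V\cap\ptl C$. The map $\Xi_\infty$ identifies a neighborhood of $p$ in $\Sg$ with a neighborhood of $(\pi_\infty(p),0)$ in $(\Sg\cap\Gamma_\infty)\times[0,s)$. Near $\pi_\infty(p)$, the set $\Sg\cap\Gamma_\infty$ is a cross-section of the flow on the smooth manifold $\Sg\cap\intt C$. Sliding along trajectories, it is locally homeomorphic to a smooth transversal of dimension $n-1$. This proves (iv).
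\end{proof}

\begin{corollary}\label{cor:conv}
Let $C_i\subset\rr^{n+1}$ be convex bodies converging in Hausdorff distance to a convex body $C$, and let $E_i\subset C_i$ be isoperimetric regions with $|E_i|\to v\in(0,|C|)$. Then a subsequence converges in $L^1$ to a set $E$, and Theorem~\ref{thm:conv} applies with $U=\rr^{n+1}$ and any compact set $A$ disjoint from $Z(E)$, a set of dimension at most $n-3$.

Assume that $n\le2$, or that $n\le6$ and $\ptl C$ is of class $C^1$. Then, for every $\alpha<1$ and large $i$, there are homeomorphisms $\Phi_i:C\to C_i$ with $\Phi_i(E)=E_i$ and $\Phi_i(\Sg)=\Sg_i$ such that $\Phi_i-\id$ and $\Phi_i^{-1}-\id$ tend to $0$ in $C^{0,\alpha}$.
\end{corollary}

\begin{proof}
By Lemmata~\ref{lem:isop} and \ref{lem:known}(iii), the $E_i$ are $\La$-minimizers with a common $\La$. Apply Lemma~\ref{lem:compact} and Theorem~\ref{thm:dim}. Under the last assumption $Z(E)=\emptyset$ by Theorem~\ref{thm:dim} or Remark~\ref{rem:C1}, and we take $A=C$.
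\end{proof}

\begin{corollary}\label{cor:manifold}
The free boundary $\Sg$ of an isoperimetric region in a convex body $C\subset\rr^{n+1}$ is connected. Outside a closed set of dimension at most $n-3$, which is empty if $n\le2$, it is a topological manifold with boundary $\Sg\cap\ptl C$.
\end{corollary}

\begin{proof}
For the second assertion, apply Theorem~\ref{thm:conv}(iv) to a constant sequence, with $A$ a single flat point, and use Theorem~\ref{thm:dim}. The first one, which was asked in \cite[\S~5]{RV}, needs no boundary regularity. By Lemma~\ref{lem:isop}, $\intt C$ is the union of the connected and relatively closed sets $\overline E\cap\intt C$ and $\intt C\setminus E$. Their intersection $\Sg\cap\intt C$ is connected because $\intt C$, being homeomorphic to $\rr^{n+1}$, is unicoherent.
\end{proof}

\begin{remark}\label{rem:lipschitz}
Property (i) of Theorem~\ref{thm:conv} can fail for $\alpha=1$ even if the regions are disregarded. If $f:C\to C'$ is an $L$-bilipschitz homeomorphism, comparing volumes of small balls gives $\vartheta(C_x)\le L^{2n+2}\vartheta(C'_{f(x)})$. So smooth bodies cannot converge to a cube in Lipschitz distance, and Theorem~3.4 of \cite{RV} does not hold as stated. The results we have taken from \cite{RV} do not depend on it.
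\end{remark}

\section{Isoperimetric regions of small volume}

For small volumes the limit is a ball in a cone, and all the points of its free boundary are flat. So no restriction on the dimension or on the body is needed.

\begin{theorem}\label{thm:small}
Let $C\subset\rr^{n+1}$ be a convex body, $E_i\subset C$ isoperimetric regions with $0<|E_i|\to0$, and $\la_i=|E_i|^{-1/(n+1)}$. After passing to a subsequence, there are a point $p\in\ptl C$ whose tangent cone has the least solid angle, and points $p_i\to p$, with the following property. Let $B$ be the closed ball of $C_p$ of center $0$ and volume $1$, and $S$ its free boundary. For every $0<\alpha<1$ and large $i$ there are homeomorphisms
\[
\Phi_i:B\to\la_i(\overline E_i-p_i),\qquad\Phi_i(S)=\la_i(\Sg_i-p_i),
\]
such that $\|\Phi_i-\id\|_{C^{0,\alpha}}+\|\Phi_i^{-1}-\id\|_{C^{0,\alpha}}\to0$.

Moreover, there is $v_0>0$ such that, for every isoperimetric region $E\subset C$ with $0<|E|<v_0$, the set $\overline E$ is homeomorphic to a closed ball, $\Sg$ is homeomorphic to a closed $n$-disc with boundary $\Sg\cap\ptl C$, and $\Sg\cap\intt C$ is a smooth hypersurface.
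\end{theorem}

\begin{proof}
We first identify the limit, as in \cite[Thm.~6.6]{RV}, \cite{LRV} and \cite{APPS2}. Choose $x_i\in E_i$, and assume $x_i\to p\in C$. Let $C_i=\la_i(C-x_i)$ and $F_i=\la_i(E_i-x_i)$. By Lemmata~\ref{lem:known}(iii) and \ref{lem:isop}, for large $i$ the set $F_i$ is a $\La$-minimizer and
\[
P_{C_i}(F_i)\le\La:=(n+1)\,\vartheta_0^{1/(n+1)}.
\]
The $C_i$ are uniformly thick at scale $1$ at all their points. A ball of $C_i$ centered at a point of $F_i$ either lies in $F_i$ or meets its free boundary. So Lemma~\ref{lem:density} gives $|F_i\cap B(x,1)|\ge c$ for all $x\in F_i$. As $F_i$ is connected, contains $0$ and has volume $1$, the $F_i$ are uniformly bounded. Along a subsequence, $C_i\to K$ and $F_i\to F$, with $|F|=1$ and $P_K(F)\le\La$.

For $y\in C$ and $t>0$ we have $t(y-x_i)\in C_i$ once $\la_i\ge t$. Hence $C_p\subset K$ and $\vartheta(K)\ge\vartheta(C_p)\ge\vartheta_0$. By Lemma~\ref{lem:rigid} these are equalities, $K$ is a cone, and $F$ is a ball of $K$ centered at a vertex $q$. The cone $K-q$ contains $C_p$ and has the same solid angle, so it equals $C_p$. Replacing $x_i$ by $p_i=x_i+q/\la_i$, we have $C_i\to C_p$ and $F_i\to F=C_p\cap B_r$, where $\overline F=B$.

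Let $x\in S=C_p\cap\ptl B_r$. The tangent cone of $C_p$ at $x$ is invariant along $x$, and the blow-up of $F$ is its intersection with $\{\ip{\cdot,x}<0\}$. Hence $Z(F)=\emptyset$. Take $R$ with $\overline F_i,\overline F\subset B_R$. We apply Theorem~\ref{thm:conv} to the convex bodies $C_i\cap\overline B_{3R}$, with $U=B_{3R}$ and $A=\overline B_{2R}$. The restrictions to $B$ of the resulting maps have the required properties. They take $S\cap\ptl C_p$ onto $\la_i(\Sg_i\cap\ptl C-p_i)$, and $\Sg_i\cap\intt C$ is smooth for large $i$.

Finally, $B$ is a convex body and $S$, a convex subset of a closed hemisphere with interior points, is a closed $n$-disc. So a sequence of regions violating the last assertion, with volumes tending to $0$, cannot exist.
\end{proof}

We end by showing that Theorem~\ref{thm:small} is false for $\alpha=1$, even for the restrictions of the maps to $S$. The idea is that a free boundary crosses an edge of the body orthogonally, as is known in wedges \cite{EL}, \cite{LV1}. We take a body with edges everywhere and in a dense set of directions.

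\begin{theorem}\label{thm:example}
Let $\{w_k\}_{k\ge1}$ be dense in $\mathbb S^2$, and let $C\subset\rr^3$ be the unit ball of the norm
\[
\|x\|=|x|+\sum_{k\ge1}2^{-k}|\ip{x,w_k}|.
\]
Let $E\subset C$ be any isoperimetric region and $p\in\Sg\cap\ptl C$. Then there are two sequences in $\Sg\cap\intt C$, tending to $p$, along which the tangent planes of $\Sg$ converge to two planes that make an angle of at least $\pi/6$.

In particular, for this body there are no homeomorphisms $\Phi_i:S\to\la_i(\Sg_i-p_i)$ as in Theorem~\ref{thm:small} with $\Lip(\Phi_i-\id)\to0$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:dim}, at every $x\in\Sg\cap\ptl C$ some blow-up is a half-cylinder, with unit normal $e_x\in\lin C_x$. By Lemma~\ref{lem:interior}, $e_x$ is a limit of normals to $\Sg$ at interior points tending to $x$. We claim that
\begin{equation}\label{eq:edge}
\ip{x,w_k}=0\quad\Longrightarrow\quad\ip{e_x,w_k}=0.
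\end{equation}
Indeed, since $\pm e_x\in C_x$, the one-sided derivatives of $\|\cdot\|$ at $x$ along $e_x$ and $-e_x$ are non-positive. By the convexity of each term of the norm, their sum is at least $2^{1-k}|\ip{e_x,w_k}|$.

Let $\nu$ be a normal of $C$ at $p$. As $B_{1/2}\subset C\subset\overline B_1$, we have $\ip{p,\nu}\ge|p|/2$. Since $\ip{e_p,\nu}=0$, the projection of $e_p$ onto $p^\perp$ has length at least $1/2$. So there is a unit vector $w\perp p$ with $\ip{e_p,w}\ge1/2$.

By Corollary~\ref{cor:manifold}, $\Sg\cap\ptl C$ contains arbitrarily small arcs from $p$ to points $q\neq p$, not parallel to $p$. Given one of them, take $u$ with $\ip{u,p}<0<\ip{u,q}$. For small $t>0$, one of the vectors $w\pm tu$ lies in the open cone $\{y:\ip{y,p}\ip{y,q}<0\}$. So this cone contains vectors $w_k$ arbitrarily close to $w$, and for each of them the plane $w_k^\perp$ meets the arc. By \eqref{eq:edge} we obtain points $x_j\to p$ of $\Sg\cap\ptl C$ with $\ip{e_{x_j},w}\to0$. A subsequence of $e_{x_j}$ converges to a vector $e'\perp w$. Both $e_p$ and $e'$ are limits of normals to $\Sg$ at interior points tending to $p$, and $\dist(e_p,\rr e')\ge\ip{e_p,w}\ge1/2$. This proves the first assertion.

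Let now $\Phi_i:S\to\la_i(\Sg_i-p_i)$ be a homeomorphism with $\Lip(\Phi_i-\id)=l<1$. If $y$ is an interior point of $S$, taking difference quotients we see that each unit vector of $T_yS$ is within distance $l$ of the tangent plane at $\Phi_i(y)$. So these two planes make an angle of at most $\arcsin l$. As $T_yS$ is continuous up to the boundary of $S$, the first assertion gives $2\arcsin l\ge\pi/6$.
\end{proof}

\end{document}
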